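\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\Pbb{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\Bp{\mathbb{B}_+}
\def\Xc{\mathcal{X}}
\def\Yc{\mathcal{Y}}
\def\Uc{\mathcal{U}}
\def\Sc{\mathcal{S}}
\def\Kc{\mathcal{K}}
\def\Lc{\mathcal{L}}
\newcommand\hhat{\hat{h}}
\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title[Periodic points on curves]{Periodic points on curves for hyperbolic automorphisms of smooth complex projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

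\begin{document}
\begin{abstract}
Let $f$ be an automorphism of a smooth complex projective surface with positive topological entropy, and let $C$ be an irreducible curve which is not periodic. We show that $C$ contains infinitely many periodic points in exactly two situations: it comes from an elliptic curve in an abelian surface, or, on a finite cover, it is fixed pointwise by an involution reversing an iterate of $f$. This solves the dynamical Manin--Mumford problem for these maps.

We deduce this from a theorem on marked points of one-parameter families. On the arithmetic side, the past and the future of a marked point without symmetry become independent. On the analytic side, the Green currents look the same along the two, and this is only possible for Kummer examples. Over $\overline{\Q}$ we also obtain the corresponding Bogomolov property.
\end{abstract}
\maketitle

\section{Introduction}
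\subsection{Background and motivation}
Let $(f_t)$ be an algebraic family of rational maps of $\Pbb^1$ over a complex curve, and let $\sigma$ be a marked point. If $\sigma$ is not stable, then $\sigma(t)$ is preperiodic for infinitely many $t$ \cite{DeMarco}. To ask this of two marked points simultaneously is an unlikely intersection. Since the work of Masser and Zannier \cite{MZ} and of Baker and DeMarco \cite{BD}, one expects such a coincidence to come from an algebraic relation.

For an automorphism of a surface, one marked point already gives an unlikely intersection, because periodicity constrains both the forward and the backward orbit. When the family is constant, $\sigma$ parameterizes a curve, and we arrive at the \emph{dynamical Manin--Mumford problem}: which curves contain infinitely many periodic points?

Dujardin and Favre \cite{DF} studied this question for polynomial automorphisms of the affine plane. They observed that the fixed curves of reversing involutions have this property, conjectured that there are no others, and showed that the Jacobian must have modulus one. Gauthier and Zhang \cite{GZ} recently proved the conjecture. Their proof takes place at infinity: it relies on B\"ottcher coordinates and on an algebraization theorem of Xie. Marked points in families of H\'enon maps were studied by Hsia and Kawaguchi \cite{HK}.

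An automorphism of a projective surface has no line at infinity and no B\"ottcher coordinate. Canonical heights are available \cite{Silverman,Kawaguchi}, and Cantat and Dujardin \cite{CDfinite} used them to study finite orbits of large groups. For a single automorphism, to our knowledge, the problem was open except for maps coming from abelian surfaces, where it reduces to Raynaud's theorem \cite{Raynaud}.

Families of such automorphisms were studied by Y.~Zhang \cite{Zhang}. He attaches to a marked point a forward and a backward height, identifies them with the masses of two Green currents, and shows that they vanish together. When they vanish, he passes to a limit of the iterates and traps it between a stable and an unstable manifold. Here we use his results on heights (Proposition~\ref{prop:zhang}), take similar limits for marked points of positive height, after rescaling the parameter, and solve the problem for all projective surfaces.

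\subsection{Some definitions and notations}
\subsubsection*{Hyperbolic automorphisms}
Let $f$ be an automorphism of a smooth projective surface $X$ over an algebraically closed field of characteristic zero. Let $\lambda$ be the spectral radius of $f^*$ on the N\'eron--Severi group. We call $f$ \emph{hyperbolic} if $\lambda>1$. Over $\C$ this means that $f$ has positive topological entropy. Such a map has finitely many periodic curves, and we write $\Bp$ for their union.

\subsubsection*{Kummer examples}
We call $f$ a \emph{Kummer example} if there are an abelian surface $A$ and a normal surface $X'$, each with an automorphism, an equivariant birational morphism $X\to X'$ and an equivariant finite morphism $A\to X'$.

\subsubsection*{Mirrors}
Let $V\subset X$ be a point or an irreducible curve. We call $V$ a \emph{mirror} if there are a smooth projective surface $Y$, a generically finite morphism $p\colon Y\to X$, an automorphism $g$ and an involution $\iota$ of $Y$, and an integer $r\geq1$ such that
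\[
p\circ g=f^r\circ p,\qquad \iota\circ g\circ\iota=g^{-1},
\]
and $V$ is the image of an irreducible subvariety fixed pointwise by $\iota$.

\subsubsection*{Families}
A \emph{family} $(\pi,f)$ consists of a smooth projective morphism $\pi\colon\Xc\to\Lambda$ whose fibers are surfaces, and an automorphism $f$ of $\Xc$ over $\Lambda$ which is hyperbolic on the fibers. A \emph{marked point} is a section $\sigma$ of $\pi$. We say that the family is Kummer, or that $\sigma$ is periodic, lies on a periodic curve or is a mirror, when this holds on the geometric generic fiber. If $\Lambda$ is a curve, degrees of marked points are taken in a fixed projective embedding of $\Xc$. We call $\sigma$ \emph{stable} if the degrees of $f^n\circ\sigma$, $n\in\Z$, are bounded.

\subsection{Periodic points on curves}
A periodic curve contains infinitely many periodic points precisely when an iterate of $f$ fixes it pointwise. The other curves are described by our main result.

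\begin{thm}[cf.~Sect.~\ref{sect:proofs}]\label{thm:main1}
Let $f$ be a hyperbolic automorphism of a smooth complex projective surface $X$. Let $C\subset X$ be an irreducible curve which is not periodic. Then $C$ contains infinitely many periodic points if and only if one of the following holds.
\begin{enumerate}
\item The curve $C$ is a mirror.
\item The map $f$ is a Kummer example, and $C$ has the same image in $X'$ as a curve of genus one in $A$ passing through a periodic point.
\end{enumerate}
\end{thm}

In the following common situation no cover is needed.

\begin{cor}\label{cor:simply}
Suppose that $X$ is simply connected and that $f$ has no periodic curve. Then an irreducible curve contains infinitely many periodic points if and only if it is fixed pointwise by an involution of $X$ which conjugates some $f^r$, $r\geq1$, to $f^{-r}$.
\end{cor}

\subsection{Marked points}
Theorem~\ref{thm:main1} comes from the constant case of a statement about families.

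\begin{thm}[cf.~Proposition~\ref{prop:sparse} and Lemma~\ref{lem:closure}]\label{thm:main2}
Let $(\pi,f)$ be a family over a smooth complex curve $\Lambda$, and suppose that it is not Kummer. Let $\sigma$ be a marked point such that $\sigma(t)$ is $f_t$-periodic for infinitely many $t\in\Lambda(\C)$. Then $\sigma$ is periodic, or lies on a periodic curve, or is a mirror.
\end{thm}

We do not claim a converse here. For instance, we do not decide whether an isolated fixed point of $\iota$ is periodic at infinitely many parameters.

\subsection{Height functions}
Suppose that the data are defined over $\overline{\Q}$, and let $h$ be the Weil height given by a projective embedding. The \emph{canonical height} of an algebraic point $x$ is
\[
\hhat(x)\coloneqq\lim_{n\to+\infty}\lambda^{-n}\bigl(h(f^n(x))+h(f^{-n}(x))\bigr).
\]

\begin{thm}[cf.~Sect.~\ref{sect:proofs}]\label{thm:main3}
\leavevmode
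\begin{enumerate}
\item Let $f$ be a hyperbolic automorphism over $\overline{\Q}$ which is not a Kummer example. Let $C$ be an irreducible curve over $\overline{\Q}$ which is neither periodic nor a mirror. Then $\{x\in C(\overline{\Q})\mid\hhat(x)<\varepsilon\}$ is finite for some $\varepsilon>0$.
\item Let $(\pi,f)$ be a family over a curve, defined over $\overline{\Q}$ and not Kummer. Let $\sigma$ be a marked point over $\overline{\Q}$ which is not stable, does not lie on a periodic curve and is not a mirror. Then $\{t\in\Lambda(\overline{\Q})\mid\hhat(\sigma(t))<\varepsilon\}$ is finite for some $\varepsilon>0$.
\end{enumerate}
\end{thm}

\subsection{Green currents}
Let $T^\pm$ be the Green currents of a hyperbolic automorphism $f$ of $X$, and let $\mu$ be its measure of maximal entropy. Given $c>0$, we call a pair $(a,b)\in X\times X$ \emph{$c$-matched} if there are germs of holomorphic immersions $\gamma_1\colon(\C,0)\to(X,a)$ and $\gamma_2\colon(\C,0)\to(X,b)$ such that
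\[
\gamma_1^*T^-=0,\qquad \gamma_2^*T^+=0,\qquad \gamma_1^*T^+=c\,\gamma_2^*T^-.
\]

\begin{thm}[cf.~Sect.~\ref{sect:matched}]\label{thm:main4}
If some Borel set of positive $\mu\otimes\mu$-measure consists of $c$-matched pairs, then $f$ is a Kummer example.
\end{thm}

To apply this, we follow the curves $\varphi_n\coloneqq(f^n\circ\sigma,f^{-n}\circ\sigma)$ in $\Xc\times_\Lambda\Xc$. If $\sigma$ has infinitely many periodic parameters, arithmetic equidistribution on the base makes its forward and backward measures proportional. Small discs in the curves $\varphi_n$ then converge to matched germs. If the curves are Zariski dense, a second equidistribution shows that the centers of these discs are distributed according to a product measure. Theorem~\ref{thm:main4} then applies. If the curves are not dense, their Zariski closure provides the involution.

Several ingredients are borrowed. The proportionality of the two measures, and the idea of renormalizing it, are due to Dujardin and Favre \cite{DF}. The reduction to the orbit of the diagonal under $f\times f^{-1}$ is taken from \cite{GZ}, on which Lemma~\ref{lem:closure} is modeled. Playing two equidistribution statements against each other goes back to Ullmo \cite{Ullmo} and S.-W.~Zhang \cite{SZhang}. We polarize the base by the height of the marked point, in the manner of Mavraki and Schmidt \cite{MS}. Ji and Xie \cite{JX} combined equidistribution with a similarity between phase and parameter spaces in dimension one.

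Theorem~\ref{thm:main4} rests on the work of Cantat and Dupont \cite{CD}, whose compactness argument we also adapt. Its delicate case is that of slices supported on real lines. Smooth slices were excluded for H\'enon maps in \cite{CDrigid}. On a projective surface we reach a contradiction with the Galois action on the N\'eron--Severi group.

\subsection{Examples}
A periodic curve on a K3 surface has self-intersection $-2$. The surfaces below have no such class, so Corollary~\ref{cor:simply} applies to them.

\subsubsection*{Wehler surfaces}
Let $X\subset\Pbb^2\times\Pbb^2$ be a very general intersection of hypersurfaces of degrees $(1,1)$ and $(2,2)$. Its automorphism group is the free product of the two covering involutions $\iota_1,\iota_2$ \cite{Wehler}. Put $f=\iota_1\iota_2$. The curves with infinitely many periodic points are exactly the components of the two ramification curves and their iterates.

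\subsubsection*{Surfaces of degree $(2,2,2)$}
Let $X\subset(\Pbb^1)^3$ be a very general surface of degree $(2,2,2)$. Its automorphism group is the free product of the three covering involutions \cite{CO}. In this group no positive power of $f=\iota_1\iota_2\iota_3$ is conjugate to its inverse. Hence every curve on $X$ contains only finitely many periodic points of $f$.

\section{Green currents and invariant manifolds}
In this section and the next, $f$ is a hyperbolic automorphism of a smooth complex projective surface $X$.

\subsection{Definitions and basic properties}
The following facts can be found in \cite{Cantat01,Cantat14,Kawaguchi} and \cite[Sect.~2]{CD}.

The surface $X$ is rational, or birational to a K3, Enriques or abelian surface. In the last case the Albanese map shows that $f$ is a Kummer example. In the other cases $\mathrm{Pic}^0(X)=0$.

The numbers $\lambda$ and $\lambda^{-1}$ are Galois conjugate simple eigenvalues of $f^*$ on $\mathrm{NS}(X)_\R$, with nef eigenvectors $\theta^+$ and $\theta^-$. All other eigenvalues have modulus one. By Galois conjugation,
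\begin{equation}\label{eq:galois}
\theta^+\cdot R=0\iff\theta^-\cdot R=0\qquad\text{for every }R\in\mathrm{NS}(X).
\end{equation}
An irreducible curve is periodic if and only if it is orthogonal to $\theta^\pm$. There is an effective $\R$-divisor $E$ supported on $\Bp$ such that $\theta^++\theta^--E$ is ample. The connected components of $\Bp$ can be contracted to points by a map $q\colon X\to X_0$ onto a compact normal complex space.

The class $\theta^\pm$ contains a unique positive closed current $T^\pm$. It has continuous local potentials and satisfies $f^*T^\pm=\lambda^{\pm1}T^\pm$. In particular, its pullbacks to Riemann surfaces have no atoms, and they depend continuously on the map. The probability measure $\mu$ proportional to $T^+\wedge T^-$ is invariant, mixing and hyperbolic, and gives no mass to local analytic curves. Periodic points are Zariski dense.

\begin{lem}\label{lem:finite}
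Let $\chi\colon\C^*\to X$ be holomorphic, with image not contained in $\Bp$. If $\chi^*(T^++T^-)$ has finite mass, then $\chi$ extends to $\Pbb^1$, and the mass of $\chi^*T^\pm$ is $\theta^\pm\cdot\chi_*[\Pbb^1]$. If this mass is zero, then $\chi$ is constant.
\end{lem}
\begin{proof}
Write $\omega+[E]=T^++T^-+\ddc\psi$, with $\omega$ a K\"ahler form and $\psi$ bounded above. Let $u(\tau)$ be the mean of $\psi\circ\chi$ on $\{|w|=e^\tau\}$. Let $v(\tau)$ be the mean of a potential of $\chi^*(T^++T^-)$ on the same circle. Then $v$ is convex with bounded slope. The function $u+v$ is convex with at most linear growth, so its slope is bounded too. Its second derivative dominates the radial distribution of $\chi^*\omega$. Thus $\chi$ has finite area, and extends to $\Pbb^1$. The remaining assertions follow, since the slices have no atoms and only the curves in $\Bp$ are orthogonal to $\theta^\pm$.
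\end{proof}

\subsection{Stable and unstable manifolds}
We use Pesin theory and the laminar structure of $T^\pm$ in the following form; see \cite{BLS,Cantat01,Dujardin} and \cite[Sects.~3 and~4]{CD}.

\begin{prop}\label{prop:pesin}
There is an invariant Borel set $\Omega\subset\supp\mu\setminus\Bp$ of full measure with the following properties.
\begin{enumerate}
\item Let $a\in\Omega$, and let $E^u_a\subset T_aX$ be the unstable line. The unstable manifold $W^u(a)$ is the image of an injective holomorphic immersion $\xi^u_a\colon E^u_a\to X\setminus\Bp$, with $\xi_a^u(0)=a$ and $f\circ\xi^u_a=\xi^u_{f(a)}\circ Df$. Two unstable manifolds are equal or disjoint.
\item Let $a\in\Omega$, and let $\gamma\colon(\C,0)\to X$ be a holomorphic germ with $\gamma(0)\in W^u(a)$. Then $\gamma^*T^-$ vanishes near $0$ if and only if $\gamma$ factors holomorphically through $\xi^u_a$.
\item Put $m_a^+\coloneqq(\xi_a^u)^*T^+$. If $\mu(\Omega')=1$, then for $\mu$-almost every $a$ we have $\xi^u_a(\zeta)\in\Omega'$ for $m_a^+$-almost every $\zeta$.
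\end{enumerate}
The same holds for the stable manifolds, with the signs exchanged and $m_a^-\coloneqq(\xi^s_a)^*T^-$.
\end{prop}

Assertion (3) says that the conditional measures of $\mu$ on unstable manifolds are given by the slices of $T^+$. Let us recall why $\gamma^*T^-\neq0$ in (2) when $\gamma$ does not factor through $\xi_a^u$. The local unstable manifolds of a Pesin box carry a uniformly laminar current dominated by $T^-$. By recurrence, a backward iterate of $\gamma$ has an isolated intersection with a leaf in the support of such a current. It then meets all nearby leaves, so the slice is non-zero.

By (2), $0$ lies in the support of $m_a^\pm$. Moreover, two parameterizations of the same leaf differ by an automorphism of $\C$, that is, by an affine map.

\section{Rigidity of matched pairs}\label{sect:matched}
We prove Theorem~\ref{thm:main4}, whose hypothesis is assumed throughout this section. Multiplying $T^-$ by $c$, we reduce to $c=1$. Let $\Lc$ be the length measure of $\R$, viewed as a measure on $\C$.

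\subsection{Homogeneity of the slices}
\begin{lem}\label{lem:homog}
There is a measure $m$, equal either to the area measure of $\C$ or to $\Lc$, such that for $\mu$-almost every $a$ both $m_a^+$ and $m_a^-$ are images of $m$ by $\C$-linear isomorphisms.
\end{lem}
\begin{proof}
Let $(a,b)\in\Omega\times\Omega$ be matched. By Proposition~\ref{prop:pesin}(2), there is a germ of biholomorphism $h\colon(E^u_a,0)\to(E^s_b,0)$ with $h^*m_b^-=m_a^+$. Hence, for some $\rho>0$ and a set of pairs of positive measure, such an $h$ is defined and univalent on the disc of radius $\rho$.

Since $\mu$ is mixing, $f\times f^{-1}$ is ergodic for $\mu\otimes\mu$. So for almost every $(a,b)$, the pair $(f^{-n}(a),f^n(b))$ belongs to this set for infinitely many $n\geq0$. Composing the corresponding $h$ with $Df^{-n}$ on both sides, we get univalent maps $h_n$ into $E^s_b$. They are defined on discs exhausting $E_a^u$, they fix $0$, and $h_n^*m_b^-=m_a^+$.

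By Koebe's theorem, $h_n/h_n'(0)$ converges to the identity. Both measures contain $0$ in their support and have no atom, so $|h_n'(0)|$ stays away from $0$ and $\infty$. In the limit we obtain a linear map which identifies $m_a^+$ with $m_b^-$. By Fubini's theorem, there is therefore one measure $m$ on $\C$ to which almost all $m_a^+$ and almost all $m_a^-$ are linearly isomorphic.

Let $\Gamma$ be the closed group of complex affine maps preserving $m$. It consists of isometries, because a non-zero Radon measure without atoms is not invariant under a contraction. Hence its orbits are closed. By Proposition~\ref{prop:pesin}(3), the orbit $\Gamma\cdot0$ has full measure, so it equals $\supp m$. Comparing $m_a^+$ with $m^+_{f(a)}$, we find a linear map $\delta$ with $\delta^*m=\lambda m$. It is expanding, preserves $\supp m$ and normalizes $\Gamma$.

The translations of $\Gamma$ form a closed subgroup $\Gamma_0\subset\C$ which is invariant under the contraction $\delta^{-1}$. Thus $\Gamma_0$ is $\{0\}$, a real line, or $\C$.
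\begin{itemize}
\item If $\Gamma_0=\{0\}$, then $\Gamma$ is an abelian group of rotations. So $\supp m$ is bounded, which contradicts its invariance under $\delta$.
\item If $\Gamma_0$ is a line, it has index at most two in $\Gamma$. So $\supp m$ consists of at most two parallel lines, and invariance under $\delta$ leaves only one.
\end{itemize}
In all remaining cases $m$ is a Haar measure on $\Gamma_0$.
\end{proof}

Suppose that $m$ is the area measure. Give $E^u_a$ the norm whose unit disc has $m_a^+$-mass one. Then $Df$ multiplies this measurable norm by $\lambda^{1/2}$. The same argument applies to $E^s_a$, so the Lyapunov exponents of $\mu$ are $\pm\frac12\log\lambda$. Cantat and Dupont \cite[Sect.~1.4]{CD} proved that this equality characterizes Kummer examples. To finish the proof of Theorem~\ref{thm:main4}, we show that $m=\Lc$ is impossible.

\subsection{The case of a line}
Assume that $m=\Lc$. Let $\Uc$ be the set of holomorphic maps $\xi\colon\C\to X$ with $\xi^*T^+=\Lc$ and $\xi^*T^-=0$. Define $\Sc$ by exchanging the signs. Both sets are invariant under real translations of the variable. If $\xi\in\Uc$ and $\eta\in\Sc$, then $f\circ\xi(\cdot/\lambda)\in\Uc$ and $f\circ\eta(\lambda\,\cdot)\in\Sc$.

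After shrinking $\Omega$, every $z\in\Omega$ is recurrent and has the following two properties. The manifolds $W^u(z)$ and $W^s(z)$ have injective parameterizations $\xi_z\in\Uc$ and $\eta_z\in\Sc$ with value $z$ at $0$. And $\xi_z(x),\eta_z(x)\in\Omega$ for almost every $x\in\R$.

A holomorphic germ $k$ with $k(0)=0$ and $k^*\Lc=\Lc$ is $\pm\mathrm{id}$. By Proposition~\ref{prop:pesin}(2), it follows that
\begin{equation}\label{eq:unique}
\gamma(0)=z\in\Omega,\quad\gamma^*T^+=\Lc,\quad\gamma^*T^-=0\quad\Longrightarrow\quad\gamma=\xi_z(\pm\,\cdot)
\end{equation}
for every germ $\gamma$. The same holds for $\eta_z$.

\begin{lem}\label{lem:compact}
Let $\xi_j\in\Uc$ be such that $\xi_j(0)\to z\notin\Bp$. Then a subsequence converges uniformly near $0$. If $z\in\Omega$, its limit is $\xi_z(\pm\,\cdot)$ and the convergence is locally uniform on $\C$. The same holds for $\Sc$.
\end{lem}
\begin{proof}
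Suppose that the maps $q\circ\xi_j\colon\C\to X_0$ do not form a normal family. By Zalcman's lemma, a sequence $q\circ\xi_j(\zeta_j+\rho_j\,\cdot)$ with $\rho_j\to0$ converges to a non-constant entire curve. This curve lifts to $\chi\colon\C\to X$, and the convergence holds in $X$ outside the discrete set $\chi^{-1}(\Bp)$. The $\Lc$-mass of a disc tends to zero with its radius, so $\chi^*(T^++T^-)=0$. This contradicts Lemma~\ref{lem:finite}.

Hence a subsequence converges in $X_0$. The convergence holds in $X$ wherever the limit avoids $q(\Bp)$, in particular near $0$. If $z\in\Omega$, we conclude by \eqref{eq:unique}, since $\xi_z(\C)$ avoids $\Bp$.
\end{proof}

\begin{lem}\label{lem:chart}
Let $a\in\Omega$. There is a meromorphic map $\Phi_a\colon\C^2\dashrightarrow X$, biholomorphic near the origin, such that for a suitable choice of signs
\begin{equation}\label{eq:chart}
\Phi_a(\cdot,y)=\xi_{\eta_a(y)},\qquad\Phi_a(x,\cdot)=\eta_{\xi_a(x)}
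\end{equation}
for all small real $x,y$ with $\xi_a(x),\eta_a(y)\in\Omega$.
\end{lem}
\begin{proof}
Take a small bidisc centered at $a$ whose axes lie in $W^u(a)$ and $W^s(a)$. By Lemma~\ref{lem:compact}, for $z\in\Omega$ close to $a$ we may choose the signs so that $\xi_z$ and $\eta_z$ are close to $\xi_a$ and $\eta_a$. They then cut out a horizontal and a vertical graph through $z$, of small slope.

Two graphs of the same kind are equal or disjoint. Two graphs of different kinds meet at one point, transversally. By Proposition~\ref{prop:pesin}(2), this point has a real parameter on each of them. By Hurwitz's theorem, the closure of the family of vertical graphs is a lamination.

Let $z,z'\in\Omega$ be very close to $a$. Since $\xi_z(x)\in\Omega$ for almost every real $x$, the holonomy of this lamination from $\xi_z$ to $\xi_{z'}$ gives a homeomorphism $H$ between two real intervals. Both contain a fixed neighborhood of $0$. We claim that $H$ is an isometry.

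Being monotone, $H$ is differentiable almost everywhere. Take a point $x$ of differentiability such that $w\coloneqq\xi_z(x)\in\Omega$. Choose $n_j\to+\infty$ with $f^{n_j}(w)\to w$, and put $r_j=\lambda^{-n_j}$. The maps
\[
u_j\coloneqq f^{n_j}\circ\xi_z(x+r_j\,\cdot),\qquad \tilde u_j\coloneqq f^{n_j}\circ\xi_{z'}(H(x)+r_j\,\cdot)
\]
belong to $\Uc$. After extraction, $u_j\to\xi_w(\pm\,\cdot)$.

Let $\tau\in\R$ be such that $w_j\coloneqq\xi_z(x+r_j\tau)\in\Omega$ for all $j$. This holds for $\tau=0$ and for almost every $\tau$. For large $j$ we have $\xi_{z'}(H(x+r_j\tau))=\eta_{w_j}(y_j)$ with $y_j$ bounded. Thus $v_j\coloneqq f^{n_j}\circ\eta_{w_j}(\cdot/r_j)$ belongs to $\Sc$ and satisfies
\[
v_j(0)=u_j(\tau),\qquad v_j(r_jy_j)=\tilde u_j(\tau_j),\qquad\text{where }\tau_j\coloneqq\frac{H(x+r_j\tau)-H(x)}{r_j}\to\tau H'(x).
\]
By Lemma~\ref{lem:compact} the $v_j$ are equicontinuous at $0$. So $u_j(\tau)$ and $\tilde u_j(\tau_j)$ have the same limit.

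For $\tau=0$ this gives $\tilde u_j(0)\to w$, hence $\tilde u_j\to\xi_w(\pm\,\cdot)$ after extraction. For $\tau\neq0$ it then gives $\xi_w(\pm\tau)=\xi_w(\pm\tau H'(x))$, so $|H'(x)|=1$. A monotone function with $|H'|=1$ almost everywhere does not decrease distances. The same applies to $H^{-1}$, which proves the claim. By symmetry, the horizontal holonomies are isometries as well.

Let $I$ be the set of small real $x$ with $\xi_a(x)\in\Omega$, and $J$ the set of small real $y$ with $\eta_a(y)\in\Omega$. For $y\in J$, the holonomy from $\xi_a$ to $\xi_{\eta_a(y)}$ is an isometry which fixes $0$ and is close to the identity. So it is the identity, and likewise in the other direction. This means that
\[
\xi_{\eta_a(y)}(x)=\eta_{\xi_a(x)}(y)\qquad\text{for }(x,y)\in I\times J.
\]
Hence \eqref{eq:chart} defines a separately holomorphic map on $(\C\times J)\cup(I\times\C)$.

The sets $I$ and $J$ have full measure near $0$. By the Bernstein--Siciak cross theorem, applied in a chart at $a$, this map extends holomorphically to a neighborhood of the origin. Its differential there is invertible, because $\xi_a$ and $\eta_a$ are transverse.

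Finally we use Rothstein's theorem: if $D\subset\C$ is a domain, a meromorphic function on $\D\times D$ extends to $\C\times D$ as soon as its restriction to $\D\times\{y\}$ extends meromorphically to $\C$ for all $y$ in a non-polar set. See \cite{Shiffman,JP} for both theorems. Applying it to the coordinates of a projective embedding of $X$, first in $x$ and then in $y$, we extend $\Phi_a$ to $\C^2$.
\end{proof}

Fix $a\in\Omega$ and write $\Phi=\Phi_a$.

\begin{lem}\label{lem:periods}
The real periods of $\Phi$ form a lattice $P\subset\R^2$. Moreover $\Phi\circ\alpha=f^n\circ\Phi$ for some $n\geq1$ and some real affine map $\alpha$ with linear part $\mathrm{diag}(\pm\lambda^n,\pm\lambda^{-n})$.
\end{lem}
\begin{proof}
By continuity, for all small real $x,y$ the germs $\Phi(\cdot,y)$ and $\Phi(x,\cdot)$ satisfy the equations defining $\Uc$ and $\Sc$.

Let $z\in\Omega$ be close to $a$. Its vertical graph meets $\xi_a$ at a real parameter $x$, so by Proposition~\ref{prop:pesin}(2) it coincides with $\Phi(x,\cdot)$. The same holds for its horizontal graph. Thus $z=\Phi(x,y)$ with $x,y$ real. By \eqref{eq:unique}, $\xi_z=\Phi(x\pm\cdot,y)$ and $\eta_z=\Phi(x,y\pm\cdot)$. Since this applies to all points of $\Omega$ near $z$, we get $\Phi_z=\Phi(x\pm\cdot,y\pm\cdot)$. Also, \eqref{eq:chart} gives
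\[
f\circ\Phi_z(\cdot/\lambda,\lambda\,\cdot)=\Phi_{f(z)}(\pm\,\cdot,\pm\,\cdot).
\]

Almost every point $z=\Phi(x,y)$ near $a$ returns near $a$ infinitely often. Each return $f^n(z)=\Phi(x',y')$ therefore yields a map $\alpha$ as in the statement, with $\alpha(x,y)=(x',y')$.

If all these maps commuted, they would have a common fixed point $(x_0,y_0)$. From $|x'-x_0|=\lambda^n|x-x_0|$ we would get $x=x_0$. Then $\mu$ would charge a local curve, which is impossible. So some commutator is a non-zero translation, and it is a period of $\Phi$.

The group $P$ is discrete, since $\Phi$ is injective near the origin. It is invariant under the linear part of $\alpha$, whose eigenvalues are not of modulus one. Hence it has rank two.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main4}]
The map $\Phi$ descends to $G\coloneqq\C^2/P\simeq(\C^*)^2$, and its indeterminacy set is discrete. The two projections of $P$ are dense in $\R$. By \eqref{eq:chart} and periodicity, $\Phi(\cdot,y)\in\Uc$ and $\Phi(x,\cdot)\in\Sc$ for almost all real $x,y$.

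The positive closed current $\Phi^*T^+$ on $G$ is multiplied by $\lambda^n$ under $\alpha^*$, while $\alpha^*$ acts by $\pm1$ on $H^2(G,\R)$. So its class vanishes. As $G$ is Stein, $\Phi^*T^+=\ddc v$ with $v$ plurisubharmonic on $G$.

Let $k(s,t)$ be the mean of $v(x+is,y+it)$ over $(x,y)\in\R^2/P$. This is a convex function. Our knowledge of the slices for real $y$ and for real $x$ shows that, after subtracting an affine function, $k(s,0)=\kappa|s|$ and $k(0,t)=0$ for some $\kappa>0$. By convexity,
\[
\kappa|s|=2k(s/2,0)-k(0,-t)\leq k(s,t)\leq\tfrac12k(2s,0)+\tfrac12k(0,2t)=\kappa|s|.
\]
Thus the positive measure $\partial^2v/\partial y\partial\bar y$ has mean zero, and so vanishes. Being positive and closed, $\Phi^*T^+$ is then the pullback of a measure by the coordinate $x$. Slicing shows that this measure is $\Lc$. In the same way $\Phi^*T^-=y^*\Lc$.

Let $e=(e_1,e_2)\in P\setminus\{0\}$, and let $\zeta\in\C^2$ be generic. The curve $w\mapsto\Phi(\zeta+we)$, defined on $\C/\Z\simeq\C^*$, has $T^+$-mass $|e_1|$ and $T^-$-mass $|e_2|$. By Lemma~\ref{lem:finite}, it defines a class $R_e\in\mathrm{NS}(X)$ with
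\[
\theta^+\cdot R_e=|e_1|,\qquad\theta^-\cdot R_e=|e_2|.
\]
Choose $e,e'\in P$ with $e_1,e_1'>0$ and $e_2>0>e_2'$. The class $R_e+R_{e'}-R_{e+e'}$ is orthogonal to $\theta^+$ but not to $\theta^-$. This contradicts \eqref{eq:galois}.
\end{proof}

\section{Canonical heights and equidistribution}
From now on all families are assumed not to be Kummer, so their fibers have trivial $\mathrm{Pic}^0$. We freely replace the base by an \'etale cover of a dense open subset.

\subsection{Adelic line bundles}
We use the theory of Yuan and Zhang \cite{YZ}. Let $(\pi\colon\Xc\to S,f)$ be a family over a smooth quasi-projective variety $S$, defined over a number field $K\subset\C$. Embed $\Xc$ in a projective space, and let $\overline A$ be the restriction of $\mathcal O(1)$ with its standard nef adelic structure.

\begin{lem}\label{lem:adelic}
The sequences $\lambda^{-n}(f^{\pm n})^*\overline A$ converge to nef adelic $\R$-line bundles $\overline D^\pm$ with $(f^{\pm1})^*\overline D^\pm=\lambda\overline D^\pm$. Their heights are non-negative, vanish at periodic points and have sum $\hhat$. Their curvatures $\hat T^\pm$ are positive closed currents on $\Xc(\C)$ with continuous local potentials, which restrict to Green currents on the fibers.
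\end{lem}
\begin{proof}
This is Tate's argument, as in \cite[Sect.~6.1]{YZ}. Choose divisors $M_1,\dots,M_\rho$ on $\Xc$ forming a basis of the rational Picard group of the geometric generic fiber. Extend them to model adelic divisors, and let $\overline M$ be the resulting column vector. After shrinking $S$, we have up to linear equivalence
\[
f^*\overline M=Q\overline M+\epsilon.
\]
Here $Q$ is a rational matrix, and the entries of $\epsilon$ are bounded by a boundary divisor pulled back from $S$. This boundary divisor is $f$-invariant. By induction,
\[
\lambda^{-n}(f^n)^*\overline M=\lambda^{-n}Q^n\overline M+\sum_{j=0}^{n-1}\lambda^{-j-1}(f^j)^*\bigl(\lambda^{-(n-1-j)}Q^{n-1-j}\epsilon\bigr).
\]
Since $\lambda$ is a simple dominant eigenvalue, $\lambda^{-n}Q^n$ converges. So the right-hand side converges in the boundary topology.

The bundle $\overline A$ is a rational combination of the $\overline M_i$ plus a bounded term, so $\overline D^+$ exists. It is a limit of nef bundles, and its class on a fiber is a positive multiple of $\theta^+$. The other assertions follow from the convergence. The proof for $\overline D^-$ is the same.
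\end{proof}

Real coefficients cause no difficulty. Once the supports of the $M_i$ are removed, real multiples of the $\overline M_i$ are limits of rational multiples in the boundary topology. Thus $\overline D^\pm$ is a nef adelic line bundle in the sense of \cite{YZ} on a Zariski open set, which can be chosen to contain any given point. The measures below give no mass to its complement.

Recall that a sequence is \emph{generic} if each proper subvariety contains only finitely many of its terms.

\begin{prop}\label{prop:equi}
Let $U$ be a geometrically irreducible quasi-projective $K$-variety of dimension $e$. Let $\overline L_1,\dots,\overline L_e$ be nef adelic line bundles on $U$ such that the measure $c_1(\overline L_1)\wedge\dots\wedge c_1(\overline L_e)$ on $U(\C)$ is non-zero. Let $(x_i)$ be a generic sequence whose height for each $\overline L_k$ tends to $0$. Then the Galois orbits of the $x_i$ equidistribute towards the normalization of this measure.
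\end{prop}
\begin{proof}
When the $\overline L_k$ are all equal, this is \cite[Theorems~5.3.3 and~5.4.3]{YZ}. In general, apply that case to $\sum s_k\overline L_k$ with $s_k\in\Q_{>0}$. The measure $(\sum s_kc_1(\overline L_k))^e$ is always a multiple of the same limit. Hence so is each of its coefficients as a polynomial in the $s_k$.
\end{proof}

\subsection{Stable marked points}
Over a complex curve, the currents $\hat T^\pm$ are defined by the same limit. They are the Green currents of \cite{Zhang}, up to normalization.

\begin{prop}[{\cite[Theorems~1.2 and~1.5, Sect.~3]{Zhang}}]\label{prop:zhang}
Let $\sigma$ be a marked point of a family over a complex curve, not lying on a periodic curve. Then the mass of $\sigma^*\hat T^\pm$ is the finite limit
\[
\hhat_f^\pm(\sigma)=\lim_{n\to+\infty}\lambda^{-n}\deg(f^{\pm n}\circ\sigma).
\]
If one of these two heights vanishes, then $\sigma$ is stable.
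\end{prop}

\begin{lem}\label{lem:stable}
A stable marked point which is periodic at infinitely many parameters is periodic.
\end{lem}
\begin{proof}
Two distinct sections of bounded degree agree at a bounded number of parameters. Choose more periodic parameters than this bound, and let $n$ be a common period. Then $f^n\circ\sigma=\sigma$.
\end{proof}

\subsection{Independence of the past and the future}\label{sect:setting}
Let $(\pi,f)$ be a family over a complex curve $\Lambda$. Let $\sigma$ be a marked point which is not stable and does not lie on a periodic curve. We assume one of the following.
\begin{itemize}
\item[(H1)] The point $\sigma(t)$ is periodic for infinitely many $t$.
\item[(H2)] The data are defined over $\overline{\Q}$, and $\hhat(\sigma(t_i))\to0$ for a sequence of distinct $t_i\in\Lambda(\overline{\Q})$.
\end{itemize}

The data are defined over a finite extension of $\Q(s_1,\dots,s_d)$, where the $s_k\in\C$ are algebraically independent. Under (H2) we take $d=0$. Spreading out, we obtain a number field $K\subset\C$, a smooth geometrically irreducible $K$-variety $S$ of dimension $d+1$, and a smooth morphism $\varrho\colon S\to\Gm^d$. We also obtain a family and a marked point over $S$, for which we keep the same letters.

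Let $s\in(\C^*)^d$ have algebraically independent coordinates. Each component of the curve $\Lambda_s\coloneqq\varrho^{-1}(s)$ then carries a copy of the original data, twisted by an automorphism of $\C$. In particular, genera, degrees and geometric heights do not depend on such an $s$.

Let $\overline H_k$ be the pullback to $S$ of the Weil-metrized bundle of the $k$-th coordinate. The product of their curvatures is the pullback of the Haar measure $ds$ of the unit torus. Put $\nu_s^\pm\coloneqq\sigma^*\hat T^\pm|_{\Lambda_s}$ and
\[
\nu^\pm\coloneqq\sigma^*\hat T^\pm\wedge c_1(\overline H_1)\wedge\dots\wedge c_1(\overline H_d)=\int\nu_s^\pm\,ds.
\]
This is Fubini's theorem for currents with continuous potentials. By Proposition~\ref{prop:zhang}, both measures are finite and non-zero. Let $\nu$ be the probability measure proportional to $\nu^+$.

Finally, put $\Yc\coloneqq\Xc\times_S\Xc$, with projections $p_1,p_2$ to $\Xc$ and $\pi$ to $S$. Define
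\[
\varphi_n\coloneqq(f^n\circ\sigma,f^{-n}\circ\sigma)\colon S\to\Yc,\qquad\mathfrak m\coloneqq\int\mu_t\otimes\mu_t\,d\nu(t).
\]

\begin{prop}\label{prop:indep}
\leavevmode
\begin{enumerate}
\item There is $c>0$ such that $\nu_s^+=c\,\nu_s^-$ for almost every $s$.
\item Suppose that $\bigcup_{n\in\Z}\varphi_n(S)$ is Zariski dense in $\Yc$. Then there is a sequence $n_j\to+\infty$ such that the subvarieties $\varphi_{n_j}(S)$ form a generic sequence and $(\varphi_{n_j})_*\nu\to\mathfrak m$.
\end{enumerate}
\end{prop}
\begin{proof}
There is a generic sequence $t_i\in S(\overline{\Q})$ whose heights for $\sigma^*\overline D^\pm$ and for the $\overline H_k$ tend to $0$. Under (H2) this is the assumption. Under (H1), the periodic parameters spread out to infinitely many hypersurfaces of $S$, each dominating $\Gm^d$. In each of them, the points above torsion points are Zariski dense, and all the heights vanish at these points.

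By Proposition~\ref{prop:equi}, the Galois orbits of the $t_i$ equidistribute towards the normalizations of both $\nu^+$ and $\nu^-$. So $\nu^+=c\,\nu^-$, and (1) follows by disintegration.

Exchanging the two factors of $\Yc$ sends $\varphi_n$ to $\varphi_{-n}$. So in (2) the union over $n\geq0$ is already dense. Enumerate the proper $K$-subvarieties of $\Yc$, and choose $n_j$ such that $\varphi_{n_j}(S)$ lies in none of the first $j$. Consider on $\Yc$ the $d+5=\dim\Yc$ nef bundles
\[
p_1^*\overline D^\pm,\quad p_2^*\overline D^\pm,\quad\pi^*\sigma^*\overline D^+,\quad\pi^*\overline H_1,\dots,\pi^*\overline H_d.
\]
By Fubini's theorem again, the product of their curvatures is a positive multiple of $\mathfrak m$.

Fix a distance inducing the weak topology on probability measures. For each $j$, choose $i$ so large that $y_j\coloneqq\varphi_{n_j}(t_i)$ satisfies the following:
\begin{itemize}
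\item it avoids the first $j$ subvarieties;
\item its heights for the bundles above are at most $1/j$;
\item the uniform measure on its Galois orbit is $1/j$-close to $(\varphi_{n_j})_*\nu$.
\end{itemize}
Proposition~\ref{prop:equi}, applied to $(y_j)$, gives (2).
\end{proof}

\section{Sparsity of symmetric orbits}
\subsection{Limit discs}
We keep the setting of Sect.~\ref{sect:setting}.

\begin{prop}\label{prop:sparse}
The orbit of $(\sigma,\sigma)$ under $f\times f^{-1}$ is not Zariski dense in the square of the geometric generic fiber.
\end{prop}
\begin{proof}
Suppose that it is dense. We let $n$ run through the sequence of Proposition~\ref{prop:indep}(2), and we show that $\mathfrak m$ charges a compact set of $c$-matched pairs. The letter $C$ denotes constants independent of $n$ and $s$.

\emph{A compact family of discs.}
Let $U\subset\Yc$ be a dense affine open set, embedded as a closed subvariety of $\mathbb A^N$ by non-constant functions $z_1,\dots,z_N$. Choose $M$ with $\mathfrak m(U\cap\{\|z\|<M\})>1/2$.

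Consider the holomorphic maps $\psi\colon\D\to U(\C)$ with $\|\psi(0)\|\leq M$ whose coordinates omit $0$ and $1$. Let $\Kc_M$ be the closure of this set of maps. By Schottky's theorem, $\Kc_M$ is compact, and there is $M'$ such that $\|\psi\|\leq M'$ on $\D_{1/2}$ for every $\psi\in\Kc_M$.

Fix a Hermitian metric on $\Xc(\C)$. We claim that
\begin{equation}\label{eq:eps}
\varepsilon(\delta)\coloneqq\sup_{\psi\in\Kc_{M'}}(p_1\circ\psi)^*\hat T^+\bigl(\{w\in\D_{1/2}\mid\|(p_1\circ\psi)'(w)\|<2\delta\}\bigr)
\end{equation}
tends to $0$ with $\delta$. Indeed, let $\psi_k\to\psi$ and $\delta_k\to0$. If $p_1\circ\psi$ is constant, the measures tend to zero. Otherwise the sets shrink to a finite set, on which the limit measure has no mass. The same holds for $p_2$ and $\hat T^-$.

\emph{The hyperbolic metric.}
Fix a large $n$, and a parameter $s$ with algebraically independent coordinates such that $\nu_s^+=c\,\nu_s^-$. Let $\Sigma\subset\Lambda_s$ be the set of points $t$ such that $\varphi_n(t)\in U$ and no coordinate of $\varphi_n(t)$ is $0$ or $1$.

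Since the sequence $\varphi_n(S)$ is generic, $\Sigma$ is a cofinite subset of $\Lambda_s$, and it is hyperbolic. By Proposition~\ref{prop:zhang}, the functions $z_k\circ\varphi_n$ have degree at most $C\lambda^n$. So $\Sigma$ has at most $C\lambda^n$ punctures. By the Gauss--Bonnet formula, its hyperbolic area measure $\mathcal A$ has mass at most $C\lambda^n$.

For $t\in\Sigma$, let $h_t\colon\D\to\Sigma$ be a universal covering of the component of $t$, with $h_t(0)=t$. Put $\psi_t\coloneqq\varphi_n\circ h_t$. For any positive measures $\alpha,\beta$ on $\Sigma$ we have
\begin{equation}\label{eq:transport}
\int h_t^*\alpha(\D_{1/2})\,d\beta(t)=\int h_t^*\beta(\D_{1/2})\,d\alpha(t).
\end{equation}
Indeed, both sides integrate against $\alpha\otimes\beta$ the number of geodesic segments of length less than a fixed constant between two points.

On $\Sigma$, set
\[
m\coloneqq\varphi_n^*p_1^*\hat T^+=\lambda^n\nu_s^+=c\,\varphi_n^*p_2^*\hat T^-,\qquad\Sigma_M\coloneqq\{t\in\Sigma\mid\|\varphi_n(t)\|\leq M\}.
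\]
If $t\in\Sigma_M$, then $\psi_t\in\Kc_M$. If $h_t(\D_{1/2})$ meets $\Sigma_M$, then $\psi_t\in\Kc_{M'}$.

\emph{Most discs are immersed.}
Let $G\subset\Sigma_M$ be the set where $\|(p_1\circ\psi_t)'(0)\|<\delta$. Apply \eqref{eq:transport} to $m|_G$ and $\mathcal A$. By \eqref{eq:eps},
\[
m(G)\leq C\varepsilon(\delta)\mathcal A(\Sigma)\leq C\varepsilon(\delta)\lambda^n.
\]
So $\nu_s^+(G)\leq C\varepsilon(\delta)$. The same bound holds for $p_2$.

\emph{Most discs are almost unstable in the first factor and almost stable in the second.}
Let $\omega$ be a Fubini--Study form on $S$. Put
\[
\Theta\coloneqq p_1^*\hat T^-+p_2^*\hat T^++\pi^*\omega.
\]
On $\Sigma$, the measure $\beta\coloneqq\varphi_n^*\Theta=\lambda^{-n}(\nu_s^-+\nu_s^+)+\omega$ has mass at most $C$. By compactness of $\Kc_{M'}$, we have $h_t^*(m|_{\Sigma_M})(\D_{1/2})\leq C$ for every $t$. Then \eqref{eq:transport} gives
\[
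\int_{\Sigma_M}\psi_t^*\Theta(\D_{1/2})\,dm(t)\leq C.
\]
Hence the set of $t\in\Sigma_M$ with $\psi_t^*\Theta(\D_{1/2})>\lambda^{-n/2}$ has $\nu_s^+$-measure at most $C\lambda^{-n/2}$.

\emph{Passage to the limit.}
Let $Z_n$ be the set of points $\psi(0)$, where $\psi\in\Kc_M$ satisfies
\[
\|(p_i\circ\psi)'(0)\|\geq\delta\ \ (i=1,2),\qquad\psi^*p_1^*\hat T^+=c\,\psi^*p_2^*\hat T^-,\qquad\psi^*\Theta(\D_{1/2})\leq\lambda^{-n/2}.
\]
These conditions are closed, so the $Z_n$ form a decreasing sequence of compact sets.

For large $n$, the set $U\cap\{\|z\|<M\}$ has $(\varphi_n)_*\nu$-measure at least $1/2$. Choose $\delta$ small and integrate the previous estimates over $s$. We obtain $(\varphi_n)_*\nu(Z_n)\geq1/4$ for all large $n$. Since $(\varphi_n)_*\nu\to\mathfrak m$, the compact set $Z\coloneqq\bigcap_nZ_n$ has $\mathfrak m(Z)\geq1/4$.

Every point of $Z$ is the center of a disc $\psi$ as above with $\psi^*\Theta=0$ near $0$. Such a disc lies in a fiber of $\pi$, and its two projections show that $\psi(0)$ is a $c$-matched pair of that fiber.

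The measure $\nu$ gives no mass to proper subvarieties of $S$. So there is $t\in S(\C)$, lying on no proper $K$-subvariety, with $\mu_t\otimes\mu_t(Z)>0$. By Theorem~\ref{thm:main4}, $f_t$ is a Kummer example. But an isomorphism of fields $\C\simeq\overline{\C(\Lambda)}$ carries $f_t$ to the geometric generic fiber of the original family. This is a contradiction.
\end{proof}

\subsection{Orbit closures}
\begin{lem}\label{lem:closure}
Let $f$ be a hyperbolic automorphism of a smooth projective surface $X$ over $\C$ or $\overline{\C(\Lambda)}$. Let $V\not\subset\Bp$ be an irreducible curve or a non-periodic point. Put $F=f\times f^{-1}$ and $\Delta_V=\{(x,x)\mid x\in V\}$. Let $Z$ be the Zariski closure of $\bigcup_{n\in\Z}F^n(\Delta_V)$.

If $Z\neq X\times X$, then $\dim Z=2$ and $V$ is a mirror. If moreover $X$ is simply connected and $\Bp=\emptyset$, one can take $Y=X$ and $p=\mathrm{id}$.
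\end{lem}
\begin{proof}
The involution $\iota(x,y)=(y,x)$ satisfies $\iota F\iota=F^{-1}$ and fixes $\Delta_V$ pointwise. So it preserves $Z$. The singular locus of $Z$ is a proper closed $F$-invariant subset, hence it does not contain $\Delta_V$. Therefore $\Delta_V$ lies in a unique component $W$ of $Z$. We have $\iota(W)=W$ and $F^r(W)=W$ for some $r\geq1$, and the other components of $Z$ are iterates of $W$.

Each projection of $W$ is an irreducible $f^r$-invariant closed set containing $V$. So it is $X$. Suppose that $\dim W=3$. Over a Zariski dense set of periodic points, the fiber of $W$ is then a union of periodic curves. This forces $W\subset X\times\Bp$, which is absurd. Thus $\dim W=2$.

Let $Y$ be the minimal resolution of the normalization $\widetilde W$ of $W$. The maps $F^r$ and $\iota$ lift to $Y$. Since $\Delta_V$ meets the smooth locus of $W$, it has a strict transform in $Y$, which is fixed pointwise by $\iota$. Taking for $p$ the first projection, we see that $V$ is a mirror.

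Suppose that $\Bp=\emptyset$. A curve contracted by the first projection $\widetilde W\to X$ would be periodic, and its second projection would be a periodic curve of $X$. So $\widetilde W\to X$ is finite. Its branch divisor is periodic, hence empty. By purity, the map is \'etale. If $X$ is simply connected, it is an isomorphism.
\end{proof}

\subsection{Proofs of the main results}\label{sect:proofs}
\begin{proof}[Proof of Theorems~\ref{thm:main2} and~\ref{thm:main3}(2)]
In Theorem~\ref{thm:main2}, assume that $\sigma$ is not periodic and does not lie on a periodic curve. By Lemma~\ref{lem:stable} it is not stable, and (H1) holds. If the conclusion of Theorem~\ref{thm:main3}(2) fails, then (H2) holds. In both cases, Proposition~\ref{prop:sparse} and Lemma~\ref{lem:closure} show that $\sigma$ is a mirror.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main1} and~\ref{thm:main3}(1)]
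Suppose first that $f$ is not a Kummer example. Assume that $C$ contains infinitely many periodic points or, over $\overline{\Q}$, a sequence of distinct points whose height tends to $0$.

Let $\Lambda$ be the normalization of $C$. Consider the constant family $X\times\Lambda$ with its tautological marked point $\sigma$. It does not lie on a periodic curve, and it is not stable because $\theta^\pm\cdot C>0$. By Proposition~\ref{prop:sparse} and Lemma~\ref{lem:closure}, the Zariski closure of $\bigcup_n\varphi_n(\Lambda)$ in $X\times X\times\Lambda$ has dimension three. Its projection to $X\times X$ is thus a proper subvariety containing the orbit of $\Delta_C$. By Lemma~\ref{lem:closure} again, $C$ is a mirror.

Suppose now that $f$ is a Kummer example. The automorphism of $A$ has no root of unity among the eigenvalues of its linear part. So it has a fixed point, and with this point as origin, its periodic points are the torsion points. By Raynaud's theorem \cite{Raynaud}, an irreducible curve in $A$ contains infinitely many of them if and only if it is a torsion translate of an elliptic curve. Hence $C$ contains infinitely many periodic points if and only if (2) holds.

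It remains to show that a mirror $C$ contains infinitely many periodic points. We argue as in \cite[Proposition~7.1]{DF}. Let $\widetilde C\subset Y$ be a curve above $C$ fixed pointwise by $\iota$. If $x\in\widetilde C\cap g^{-n}(\widetilde C)$, then
\[
g^n(x)=\iota g^n(x)=g^{-n}\iota(x)=g^{-n}(x),
\]
so $x$ is periodic. The map $g$ is hyperbolic and $\widetilde C$ is not periodic, so $\widetilde C\cdot g^{-n}(\widetilde C)\to+\infty$.

By a theorem of Arnold \cite{Arnold}, the intersection multiplicities of a germ of curve with the iterates of another one under a local biholomorphism are bounded, provided they are all finite. Thus each periodic point contributes a bounded amount to these intersection numbers. So $\widetilde C$, and hence $C$, contains infinitely many periodic points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simply}]
If $f$ were a Kummer example, the absence of periodic curves would give $X'=X$, and $A\to X$ would be \'etale. This is impossible, since $X$ is simply connected. We conclude by the previous proof and the last assertion of Lemma~\ref{lem:closure}.
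\end{proof}

\begin{thebibliography}{99}
\bibitem{Arnold} V.~I. Arnold, \emph{Bounds for Milnor numbers of intersections in holomorphic dynamical systems}, in Topological methods in modern mathematics, Publish or Perish, 1993.
\bibitem{BD} M. Baker and L. DeMarco, \emph{Preperiodic points and unlikely intersections}, Duke Math. J. 159 (2011).
\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993).
\bibitem{Cantat01} S. Cantat, \emph{Dynamique des automorphismes des surfaces K3}, Acta Math. 187 (2001).
\bibitem{Cantat14} S. Cantat, \emph{Dynamics of automorphisms of compact complex surfaces}, in Frontiers in complex dynamics, Princeton Univ. Press, 2014.
\bibitem{CDfinite} S. Cantat and R. Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, Compos. Math. 160 (2024).
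\bibitem{CDrigid} S. Cantat and R. Dujardin, \emph{Some rigidity results for polynomial automorphisms of $\C^2$}, arXiv:2411.10339.
\bibitem{CD} S. Cantat and C. Dupont, \emph{Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020). Section numbers refer to arXiv:1410.1202.
\bibitem{CO} S. Cantat and K. Oguiso, \emph{Birational automorphism groups and the movable cone theorem for Calabi--Yau manifolds of Wehler type via universal Coxeter groups}, Amer. J. Math. 137 (2015).
\bibitem{DeMarco} L. DeMarco, \emph{Bifurcations, intersections, and heights}, Algebra Number Theory 10 (2016).
\bibitem{Dujardin} R. Dujardin, \emph{Laminar currents and birational dynamics}, Duke Math. J. 131 (2006).
\bibitem{DF} R. Dujardin and C. Favre, \emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms}, J. Eur. Math. Soc. 19 (2017).
\bibitem{GZ} T. Gauthier and Y. Zhang, \emph{The dynamical Manin--Mumford conjecture for automorphisms of H\'enon type}, arXiv:2611.28843.
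\bibitem{HK} L.-C. Hsia and S. Kawaguchi, \emph{Heights and periodic points for one-parameter families of H\'enon maps}, preprint, 2018.
\bibitem{JP} M. Jarnicki and P. Pflug, \emph{Separately analytic functions}, European Mathematical Society, 2011.
\bibitem{JX} Z. Ji and J. Xie, \emph{DAO for curves}, preprint, 2023.
\bibitem{Kawaguchi} S. Kawaguchi, \emph{Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint}, Amer. J. Math. 130 (2008).
\bibitem{MZ} D. Masser and U. Zannier, \emph{Torsion anomalous points and families of elliptic curves}, Amer. J. Math. 132 (2010).
\bibitem{MS} N.~M. Mavraki and H. Schmidt, \emph{On the dynamical Bogomolov conjecture for families of split rational maps}, Duke Math. J. 174 (2025).
\bibitem{Raynaud} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. 71 (1983).
\bibitem{Shiffman} B. Shiffman, \emph{Separate analyticity and Hartogs theorems}, Indiana Univ. Math. J. 38 (1989).
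\bibitem{Silverman} J.~H. Silverman, \emph{Rational points on K3 surfaces: a new canonical height}, Invent. Math. 105 (1991).
\bibitem{Ullmo} E. Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. 147 (1998).
\bibitem{Wehler} J. Wehler, \emph{K3-surfaces with Picard number 2}, Arch. Math. 50 (1988).
\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.
\bibitem{SZhang} S.-W. Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998).
\bibitem{Zhang} Y. Zhang, \emph{Marked points of families of hyperbolic automorphisms of smooth complex projective varieties}, arXiv preprint, September 2024.
\end{thebibliography}
\end{document}
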